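\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\fol}{\mathcal{F}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[M\"unzner's theorem in arbitrary codimension]
{M\"unzner's finiteness theorem for singular Riemannian foliations in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a singular Riemannian foliation of a round sphere with closed leaves, we bound the number of distinct principal curvatures and the rational Betti numbers of all leaves in terms of the codimension alone.
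\end{abstract}

\maketitle

\section{Introduction}

The classification of isoparametric hypersurfaces in spheres rests on two theorems of M\"unzner \cite{Mun}. One says that these hypersurfaces are algebraic. The other says that, however large the sphere, they have at most $6$ distinct principal curvatures and total Betti number at most $12$.

Isoparametric families are the singular Riemannian foliations of codimension one. Lytchak and Radeschi \cite{LR} extended the algebraicity theorem to closed foliations of any codimension. Analogues of the finiteness theorem are known for polar foliations, through their Weyl groups \cite{HPT}, and for regular foliations, through their classification \cite{LW}. Neither tool is available in general, and many foliations are not polar, regular or homogeneous \cite{Rad}. Our main result is the finiteness theorem for all of them.

\begin{thm}\label{T:main}
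For every $k$ there is a constant $C(k)$ with the following property. Let $\fol$ be a singular Riemannian foliation of codimension $k$ with closed leaves on a round sphere $\sphere^n$ of any dimension, and let $L$ be any leaf. Then:
\begin{enumerate}
\item every shape operator of $L$ has at most $C(k)$ distinct eigenvalues;
\item $\dim H^*(L;\QQ)\le C(k)$.
\end{enumerate}
\end{thm}

The dependence on $k$ is necessary. The principal adjoint orbits of $\mathrm{SU}(k+2)$ have $\binom{k+2}{2}$ principal curvatures in a generic direction and total Betti number $(k+2)!$. Note also that $k$ bounds neither $n$ nor the degrees of the polynomials defining $\fol$. For the latter, consider the weighted Hopf actions on $\sphere^3$.

The core of the proof is an explanation of how a foliation of small codimension can live on a large sphere. Near a generic point of a boundary face of the leaf space, $\fol$ is modelled transversally on the concentric spheres in some $\RR^{\mu+1}$, and $\mu$ is called the \emph{multiplicity} of the face. Let $m(\fol)$ be the largest multiplicity, or $0$ if there is no face.

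\begin{thm}\label{T:top}
For $\fol$ as in Theorem \ref{T:main},
\[
n\le C(k)\cdot\big(m(\fol)+1\big).
\]
Moreover, every leaf $L$ has virtually abelian fundamental group, and both $\sum_i\rank\pi_i(L)$ and the total rational Betti number of its universal cover are at most $C(k)$.
\end{thm}

Gorodski, Lange, Lytchak and Mendes asked for a universal lower bound on the diameter of leaf spaces of unit spheres \cite[Question 4]{GLLM}. Gorodski and Lytchak asked for a universal upper bound on the infimum of their curvatures \cite{GL}. These papers prove such bounds for group actions. We obtain both for foliations in each fixed codimension.

\begin{cor}\label{C:gap}
Let $\fol$ be as in Theorem \ref{T:main}, with $k\ge1$. Then some basic polynomial of degree at most $C(k)$ is non-constant on $\sphere^n$, and $\diam(\sphere^n/\fol)\ge 1/C(k)$. If $k\ge 2$, the infimum of the sectional curvatures of the principal part of $\sphere^n/\fol$ is at most $C(k)$.
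\end{cor}

The closest predecessor of our method is the rational homotopy approach of Grove and Halperin \cite{GH} to the case $k=1$. It starts from a decomposition of the sphere into two disc bundles, for which we have no substitute. Instead we treat low and high degrees separately.

In Section \ref{S:low} we bound the rational homotopy of the leaves in degrees up to any fixed multiple of $m(\fol)+1$. The tools are Gromov's proof of his Betti number theorem \cite{Gro} and a foliated form of Wilking's soul orbit theorem \cite{Wil}. In Section \ref{S:high} we divide the sphere by the homotopy of high degree, which is common to all leaves. The quotient behaves like the Borel construction of a group action, and we study the spectrum of its cohomology ring in the spirit of Quillen \cite{Qui}. If $n$ were too large, some diffeomorphism of some leaf would act on a homotopy group of bounded rank with an eigenvalue that is a root of unity of large order. This is impossible, for the same reason that the plane has no lattice with seven-fold symmetry. In Section \ref{S:poly} we use \cite{LR} to pass from Theorem \ref{T:top} to polynomials and principal curvatures.

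Our constants are not explicit, and the questions of \cite{GLLM} and \cite{GL} remain open in their codimension-free form. The polar examples suggest a further one.

\begin{quest}
Is the number of distinct principal curvatures bounded by a quadratic function of $k$?
\end{quest}

\section{Preliminaries}

Throughout, $\fol$ is a singular Riemannian foliation of the unit sphere $\sphere^n$ with closed connected leaves. Its codimension is $k$, its dimension is $\ell=n-k$, and $\pi:\sphere^n\to Y$ is the projection to the leaf space. Recall that $Y$ is a $k$-dimensional Alexandrov space of curvature $\ge1$. Cohomology has rational coefficients unless stated otherwise. A quantity is \emph{bounded} if it is bounded in terms of $k$, and $C$ denotes various such bounds.

\subsection{Tubes, strata and faces}\label{SS:tubes}
The normal space $\nu$ at a point of a leaf $L$ carries the \emph{slice foliation}. It is the cone over a closed foliation of codimension $k-1$ of the unit sphere of $\nu$, and we call its (connected) leaves \emph{slice leaves}. By the slice theorem \cite[Theorem A]{MR}, a small tube $T$ around $L$ is foliated diffeomorphic to a disc bundle in $P\times_G\nu$. Here $G\subset \mathrm O(\nu)$ preserves the slice foliation, and each leaf in $T$ is a subbundle whose fiber is a finite union of slice leaves, permuted transitively by $G$. Multiplication by a nonzero scalar, in particular by $-1$, maps leaves of $P\times_G\nu$ to leaves, since the slice foliation is defined by homogeneous polynomials \cite{LR}.

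The $G$-fixed point leaves form a subspace $\nu^0$, which splits off: $\nu=\nu^0\oplus\nu'$. The sets $L\times\nu^0$ are the local pieces of the \emph{strata}. We put $d(L)=\dim\nu'$. Leaves in $T$ outside the stratum of $L$ have smaller $d$. A leaf is \emph{principal} if $d(L)=0$, and \emph{regular} if $\dim L=\ell$.

A \emph{face point of multiplicity} $\mu\ge1$ is a point whose slice foliation is the product of a foliation by points with the concentric spheres in $\RR^{\mu+1}$. Let $\Sigma_\mu$ be the closure of the set of these points. It is a union of strata of codimension at least $\mu+1$. The number $m=m(\fol)$ is the largest $\mu$ with $\Sigma_\mu\ne\emptyset$, or $0$ if there is none. For $k=0$ we put $m=n$. With this convention, $m$ does not increase when we pass to a slice.

\subsection{Focal points}
We use the following facts from \cite[Sections 4 and 5]{LT}. Almost every horizontal geodesic issuing from the regular part meets only regular points and face points \cite[Lemma 4.1]{LT}. Let $\gamma$ be a horizontal unit speed geodesic that starts on a leaf $L$ and meets the regular part. The principal curvatures of $L$ in the direction $\gamma'(0)$ are the numbers $\cot t$, for the focal times $t\in(0,\pi)$. The $(n-1)$-dimensional space of normal $L$-Jacobi fields contains the $\ell$-dimensional space of vertical Jacobi fields, and these span the tangent spaces of the leaves along $\gamma$. Hence the focal multiplicity $\mu(t)$ satisfies
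\begin{equation}\label{E:focal}
\delta(t)\le\mu(t)\le\delta(t)+k-1,\qquad\text{where }\ \delta(t)=\ell-\dim L_{\gamma(t)} .
\end{equation}
In particular, if $L$ is regular and has at most $g$ distinct principal curvatures in the direction $\gamma'(0)$, then
\begin{equation}\label{E:cross}
\#\{t\in[0,\pi):\delta(t)>0\}\le g,\qquad \sum_{t\in[0,\pi)}\delta(t)\ge \ell-kg .
\end{equation}

\subsection{Distance functions and souls}
Critical points of distance functions are understood in the sense of Grove and Shiohama. Recall that the gradient flow of a smooth basic function maps leaves to leaves, and therefore preserves the strata.

\begin{lem}\label{L:smooth}
Let $A$ and $K$ be disjoint compact saturated sets such that the distance function $d_A$ has no critical points in $K$. Then $d_A$ is a uniform limit of smooth basic functions without critical points in $K$.
\end{lem}

\begin{proof}
Convolve $d_A$ with a bump kernel that depends only on the distance. As usual, the result has no critical points in $K$ once the support is small. The convolution acts by a scalar on each space of spherical harmonics. The averaging operator of $\fol$ preserves these spaces \cite[Section 3]{LR}, so the two operators commute and the result is basic.
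\end{proof}

Let $k\ge 1$ and $\Sigma=\Sigma_\mu\neq\emptyset$. Then $\pi(\Sigma)$ is a union of faces of $\partial Y$, see \cite[Section 1]{GMP}. In nonnegative curvature the distance to such a boundary stratum is concave, by a theorem of Perelman \cite{Per}; see \cite[Lemma 2.30]{Spi}. Applied to the cone over $Y$, this shows that $d_\Sigma\le\pi/2$ and that
\begin{equation}\label{E:concave}
(\sin d_\Sigma)''\le-\sin d_\Sigma
\end{equation}
along minimal geodesics of $Y\setminus\pi(\Sigma)$. Horizontal geodesics project to piecewise minimal ones, and $d_\Sigma$ is semiconcave on $\sphere^n\setminus\Sigma$. So \eqref{E:concave} holds along all horizontal geodesics in $\sphere^n\setminus\Sigma$. The next lemma is proved like its homogeneous model in \cite{Wil}.

\begin{lem}\label{L:soul}
There is a unique leaf $L_s$ at maximal distance from $\Sigma=\Sigma_\mu$. The inclusion $L_s\to\sphere^n\setminus\Sigma$ is a homotopy equivalence, and $L_s$ is $(\mu-1)$-connected. Every leaf outside $\Sigma$ is diffeomorphic to a leaf in a small tube around $L_s$.
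\end{lem}

\begin{proof}
By \eqref{E:concave}, the maximum is attained on a single leaf and $d_\Sigma$ has no other critical points outside $\Sigma$. By Lemma \ref{L:smooth}, any compact subset of $\sphere^n\setminus\Sigma$ can be pushed into a small tube around $L_s$ by a foliated flow that fixes $L_s$ and $\Sigma$. Finally, $\sphere^n\setminus\Sigma$ is $(\mu-1)$-connected by general position.
\end{proof}

\subsection{Fundamental groups}
The following is a variant of results in \cite{GR} and \cite{KR}.

\begin{lem}\label{L:pi1}
Let $n\ge2$ and let $L_0$ be a principal leaf.
\begin{enumerate}
\item The cohomology groups of the holonomy covers of the regular leaves form a constant local system on the regular part.
\item Some finite cover $L_0'$ of $L_0$ is an orientable simple space with $H^*(L_0')=H^*(L_0)$.
\item The fundamental group of every leaf is virtually abelian.
\end{enumerate}
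\end{lem}

\begin{proof}
Up to homotopy, the regular part fibers over the classifying space $\mathcal B$ of its quotient orbifold, with fiber $L_0$. Its fundamental group is normally generated by small circles around the face points of multiplicity one. Such a circle can be chosen to be the fiber of a circle bundle whose total space is a principal leaf. Hence $\pi_1(\mathcal B)=1$, which proves (1).

It also follows that $\pi_1(L_0)$ has finitely many generators $c_i$, each of which comes from $\pi_2(\mathcal B)$ or is the fiber class of a circle bundle structure on $L_0$. In both cases $c_i$ is the track of a homotopy from the identity to itself, on a cover $L_i\to L_0$ of degree at most two. So $c_i$ is central in $\pi_1(L_i)$ and acts trivially on the higher homotopy groups. Let $L_0'$ be an orientable finite normal cover of $L_0$ that covers all $L_i$. Then $L_0'$ is simple. The homotopies lift to $L_0'$ and show that the deck transformations $c_i$ are homotopic to the identity. This proves (2).

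Every leaf is the base of a bundle with total space $L_0$, so (3) follows.
\end{proof}

If $\pi_1(L)$ is virtually $\ZZ^h$, we call $h$ its rank. Let $\tilde L$ be the universal cover. For any connected cover $\hat L$ of $L$ and any local system $E$ on $\hat L$, the Cartan--Leray spectral sequence gives
\begin{equation}\label{E:local}
\dim H^{\le j}(\hat L;E)\le 2^h\cdot\rank E\cdot\dim H^{\le j}(\tilde L).
\end{equation}

\subsection{Rational homotopy}\label{SS:rational}
We need four facts about simply connected spaces, all from \cite{FHT}.
\begin{enumerate}
\item[(R1)] If $Z\to Z'$ is injective on rational homotopy groups, then the rational category of $Z$ is at most that of $Z'$ (Theorem 28.6).
\item[(R2)] Let $Z\to E\to B$ be a fibration in which $Z$ has finite rational category. Then the image of $\pi_{*+1}(B)\otimes\QQ\to\pi_*(Z)\otimes\QQ$ is finite dimensional and lies in odd degrees (Proposition 28.8).
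\item[(R3)] If $Z$ has finite rational category and $\dim\pi_*(Z)\otimes\QQ<\infty$, then $\dim H^*(Z)<\infty$, that is, $Z$ is \emph{elliptic} (Proposition 32.4).
\item[(R4)] Let $Z$ be elliptic, with top cohomology in degree $N$. Let $o_i$ and $e_j$ be the odd and even degrees of a homogeneous basis of $\pi_*(Z)\otimes\QQ$. Then $N=\sum o_i-\sum(e_j-1)$, and all these degrees are smaller than $2N$ (Theorem 32.6).
\end{enumerate}

\section{Topology of the leaves in low degrees}\label{S:low}

\subsection{Gromov's theorem with coefficients}
Call a sheaf of $\QQ$-vector spaces on $Y$ \emph{constructible} if it is locally constant, with finite dimensional stalks, on the image of each stratum.

\begin{prop}\label{P:gromov}
If all stalks of a constructible sheaf $\mathcal S$ have dimension at most $\sigma$, then $\dim H^*(Y;\mathcal S)\le C\sigma$.
\end{prop}

We follow Yamaguchi's version of Gromov's argument. It has two ingredients.

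The first is Yamaguchi's rescaling theorem \cite[Theorem 3.1 and Remark 3.2]{Fuj}. Suppose that pointed $k$-dimensional Alexandrov spaces $Y_i$ of curvature $\ge-1$ converge to a space $Z$ of positive dimension, and let $x\in Z$. Then there is $r(x)>0$, depending only on $Z$, $x$ and $k$, and along a subsequence there are points $x_i\to x$ for which one of the following holds:
\begin{enumerate}
\item[(a)] $d_{x_i}$ has no critical values in $(0,r(x)]$;
\item[(b)] there are $\delta_i\to0$ such that $d_{x_i}$ has no critical values in $[\delta_i,r(x)]$, and every limit of $(\delta_i^{-1}Y_i,x_i)$ has larger dimension than $Z$.
\end{enumerate}

The second is Gromov's covering lemma \cite{Gro}, \cite[Section 5]{Che}. For open sets $U\subset U'$, let $b(U,U')$ be the rank of $H^*(U';\mathcal S)\to H^*(U;\mathcal S)$. Given finitely many chains $U^0_\alpha\subset\dots\subset U_\alpha^{k+1}$ of open sets,
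\begin{equation}\label{E:cover}
b\Big(\bigcup_\alpha U^0_\alpha,\bigcup_\alpha U_\alpha^{k+1}\Big)\le C\sum_{j=0}^k\ \sum_{I\neq\emptyset} b\Big(\bigcap_{\alpha\in I}U^j_\alpha,\bigcap_{\alpha\in I}U^{j+1}_\alpha\Big).
\end{equation}
This is a formal consequence of the Mayer--Vietoris sequence and of the vanishing of cohomology above degree $k$, so it holds with coefficients in $\mathcal S$.

\begin{proof}[Proof of Proposition \ref{P:gromov}]
Write $b(y,r)=b(B(y,r),B(y,2r))$. Call a sequence $(Y_i,\mathcal S_i,y_i,r_i)$ with $r_i\le2\diam Y_i$ \emph{bad} if $b(y_i,r_i)/\sigma_i\to\infty$. If the proposition fails, a bad sequence exists. Choose one for which $(r_i^{-1}Y_i,y_i)$ converges to a space $(Z,z)$ of the largest possible dimension, and rescale so that $r_i=1$. Note that $\dim Z\ge1$.

Let $x\in Z$, let $x_i$ be as above, and fix $s\le r(x)/2$. We claim that $b(x_i,s)=O(\sigma_i)$. In case (a), choose $\delta_i\to0$ so small that $B(x_i,4\delta_i)$ is the image of a tube. The cohomology of this ball is the stalk at $x_i$, so $b(x_i,2\delta_i)\le\sigma_i$. In case (b), $b(x_i,2\delta_i)=O(\sigma_i)$ by the maximality of $\dim Z$. In both cases let $f$ be a sufficiently close approximation of $d_{x_i}$ from Lemma \ref{L:smooth}, and put $W=\{f<3s/2\}$ and $W'=\{f<3\delta_i/2\}$. The gradient flow of $f$ preserves the strata, so $H^*(W;\mathcal S_i)\to H^*(W';\mathcal S_i)$ is an isomorphism. For large $i$,
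\[
W'\subset B(x_i,2\delta_i)\subset B(x_i,4\delta_i)\subset B(x_i,s)\subset W\subset B(x_i,2s).
\]
Thus $b(x_i,s)\le\dim H^*(W;\mathcal S_i)\le b(x_i,2\delta_i)$, which proves the claim.

Cover the closed unit ball around $z$ by finitely many balls $B(x,\epsilon_x/2)$ with $10^{k+2}\epsilon_x\le\min\{r(x),1\}$. Pass to a subsequence that works for all their centers, and apply \eqref{E:cover} to the balls $U_x^j=B(x_i,10^j\epsilon_x)$. If $\bigcap_I U^j_x$ is nonempty, then the smallest of these balls and its double both lie between $\bigcap_IU^j_x$ and $\bigcap_IU_x^{j+1}$. By the claim, each term on the right of \eqref{E:cover} is $O(\sigma_i)$. The number of terms does not depend on $i$. Hence $b(y_i,1)=O(\sigma_i)$, a contradiction.
\end{proof}

\subsection{The induction}
We prove Theorem \ref{T:top} by induction on $k$. It is obvious if $k=0$ or $\ell=0$. Until the end of Section \ref{S:high} we assume that $k,\ell\ge1$ and that the theorem holds in codimension $k-1$.

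All slice leaves then have bounded total homotopy rank. By \eqref{E:local}, all their connected covers have bounded total Betti number. Let $D$ be the maximum of $2$ and the codimensions of all leaves of $\fol$. The induction hypothesis also gives
\begin{equation}\label{E:D}
D\le C(m+1).
\end{equation}
Taking maxima over all leaves $L$, put
\[
v(j)=\max_L\sum_{i\le j}\rank\pi_i(L),\qquad \beta(j)=\max_L\dim H^{\le j}(\tilde L).
\]

\begin{lem}\label{L:step1}
The numbers $v(j)$ and $\beta(j)$ are bounded in terms of $j$ and $k$.
\end{lem}

\begin{proof}
The minimal model of $\tilde L$ bounds $\beta(j)$ in terms of $j$ and $v(j)$. So we assume a bound on $v(j)$ and estimate $v(j+1)$. All bounds in this proof may depend on $j$.

Let $\mathcal H^q=R^q\pi_*\QQ$. This sheaf is constructible, and its stalks are the groups $H^q(L)$. By \eqref{E:local} and Proposition \ref{P:gromov}, $\dim H^*(Y;\mathcal H^q)$ is bounded for $q\le j$. The Leray spectral sequence converges to $H^*(\sphere^n)$, so $\dim H^0(Y;\mathcal H^{j+1})$ is bounded as well.

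By Lemma \ref{L:pi1}(1), restriction to principal leaves defines a map $\phi$ from $\mathcal H^{j+1}$ to the constant sheaf $H^{j+1}(L_0)$. At a leaf $L$, the map $\phi$ is induced by the projection $L_0\to L$. This projection factors as $L_0\to\hat L\to L$, where $\hat L$ is a finite cover of $L$ and the first map is a bundle whose fiber $F$ is a slice leaf. A class in $H^*(\hat L)$ restricts to a constant section of our local system over the regular part of the corresponding cover of the tube, since this regular part is connected. By transfer, $H^*(\hat L)$ and $H^*(L)$ therefore have the same image in $H^*(L_0)$.

The Serre spectral sequence now shows that the stalks of $\ker\phi$ and $\operatorname{coker}\phi$ have dimension at most $\dim H^{\le j}(\hat L;H^*(F))$, which is bounded by \eqref{E:local}. So Proposition \ref{P:gromov} bounds the right hand side of
\[
\dim H^{j+1}(L_0)\le\dim H^0(Y;\mathcal H^{j+1})+\dim H^1(Y;\ker\phi)+\dim H^0(Y;\operatorname{coker}\phi).
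\]

In the minimal model of the simple space $L_0'$, the number of generators of degree $j+1$ is at most $\dim H^{j+1}(L_0)$ plus the number of monomials of degree $j+2$ in the lower generators. This bounds $\rank\pi_{j+1}(L_0)$. The homotopy sequence of $L_0\to\hat L$ takes care of all other leaves.
\end{proof}

When $m$ is large, we can advance $m$ degrees at a time.

\begin{prop}\label{P:low}
For every positive integer $a$, the numbers $v(a(m+1))$ and $\beta(a(m+1))$ are bounded in terms of $a$ and $k$.
\end{prop}

\begin{proof}
By Lemma \ref{L:step1} we may assume $m\ge2$, and the ranks of the fundamental groups are bounded. Let $\Sigma=\Sigma_m$, and let $L_s$ be the leaf from Lemma \ref{L:soul}. It is simply connected.

Let $T$ be a tube around a leaf $L\subset\Sigma$. Apply Lemma \ref{L:soul} to the faces of multiplicity $m$ of the slice foliation. This gives an $(m-1)$-connected slice leaf $F$, which is $G$-invariant by uniqueness. (If $k=1$, take the whole normal sphere $F=\sphere^m$.) Hence there is a leaf $L'\subset T\setminus\Sigma$ such that $L'\to L$ is a bundle with fiber $F$ and $L'\to T\setminus\Sigma$ is a homotopy equivalence. The relative Serre spectral sequence and \eqref{E:local} give, for all $j\ge0$,
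\begin{equation}\label{E:rel}
\dim H^{\le j+m+1}(T,T\setminus\Sigma)\le C\beta(j),\qquad \dim H^{\le j+m+1}(\tilde L,\tilde L')\le C\beta(j).
\end{equation}
In the second inequality, relative cohomology refers to the map $\tilde L'\to\tilde L$.

The groups $H^q(T,T\setminus\Sigma)$ are the nonzero stalks of the Leray sheaves of the pair $(\sphere^n,\sphere^n\setminus\Sigma)$. Apply Proposition \ref{P:gromov} to the direct sum of these sheaves for $q\le j+m+1$. We get $\dim H^{\le j+m+1}(\sphere^n,\sphere^n\setminus\Sigma)\le C\beta(j)$, and therefore
\[
\dim H^{\le j+m}(L_s)\le C\beta(j).
\]
The universal cover of a leaf outside $\Sigma$ fibers over $L_s$, and the fiber is a cover of a slice leaf. So it satisfies the same estimate with a larger $C$. By \eqref{E:rel}, so do the universal covers of the leaves in $\Sigma$. Thus $\beta(j+m)\le C\beta(j)$. Since $\beta(0)=1$, the claim about $\beta$ follows.

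All generators of the minimal model of $L_s$ have degree at least $m$. The differential of a generator of degree at most $j+m-1$ is therefore a polynomial of word length at most $(j+m)/m$ in the generators of degree at most $j$. Let $w(j)$ be the number of generators of degree at most $j$. Then
\[
w(j+m-1)\le\beta(j+m-1)+(w(j)+1)^{(j+m)/m}.
\]
We reach the degree $a(m+1)$ in at most $3a$ such steps. Every leaf is linked to $L_s$ by at most two bundles whose fibers are slice leaves. This gives the claim about $v$.
\end{proof}

\section{Topology of the leaves in high degrees}\label{S:high}

\subsection{A substitute for the Borel construction}
Fix an integer $t\ge2D$, and let $P_t$ be a functorial $t$-th Postnikov section. Call a connected saturated open set $T$ \emph{small} if the inclusion of each of its leaves induces isomorphisms on $\pi_j\otimes\QQ$ for all $j>t$. By (R4), slice leaves have no rational homotopy in degrees $\ge 2D$. Hence tubes are small. For a saturated open set $U$, define
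\[
B_U=\hocolim_{T\subset U\text{ small}}P_tT,\qquad B=B_{\sphere^n}.
\]
This construction is natural under inclusions and foliated diffeomorphisms. For a tube $T$ around $L$ we have $B_T\simeq P_tT\simeq P_tL$.

Let $T\to E_T\to P_tT$ be the fiberwise rationalization \cite[I.8]{BK}, and put $E_U=\hocolim E_T$. The small sets form a basis of the saturated open sets, so $U\simeq\hocolim T$ \cite[Proposition 4.6]{DI}. The maps $T\to E_T$ are $t$-connected and induce isomorphisms in homology with all rational local coefficients. Both properties pass to $U\to E_U$, which therefore also induces isomorphisms of rational homotopy groups.

All the maps $E_T\to P_tT$ have the same homotopy fiber $Z$, namely the rationalized $t$-connected cover of any leaf. Inclusions of small sets induce equivalences of these fibers. Puppe's theorem \cite{Pup} says that a homotopy colimit of such maps has the same fiber again. So we have fibrations
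\begin{equation}\label{E:fib}
Z\to E_U\to B_U,
\end{equation}
all pulled back from the one over $B$.

\begin{lem}\label{L:MV}
The functor $U\mapsto H^*(B_U)$ has Mayer--Vietoris sequences. If an inclusion $U'\subset U$ is a homotopy equivalence, then $H^*(B_U)\to H^*(B_{U'})$ is an isomorphism.
\end{lem}

\begin{proof}
In the second statement, \eqref{E:fib} and the five lemma show that $B_{U'}\to B_U$ is bijective on $\pi_0$, on $\pi_1$ and on all $\pi_j\otimes\QQ$. For the first, let $B'$ be the homotopy pushout of $B_{U_1}\leftarrow B_{U_1\cap U_2}\to B_{U_2}$. By Puppe's theorem, the corresponding pushout of the spaces $E_{U_i}$ fibers over $B'$ with fiber $Z$. So the same argument applies to $B'\to B_{U_1\cup U_2}$.
\end{proof}

A leaf is null-homotopic in $\sphere^n$. Hence \eqref{E:fib} gives an exact sequence
\begin{equation}\label{E:ses}
0\to\pi_*(\sphere^n)\otimes\QQ\to\pi_*(B)\otimes\QQ\to\pi_{*-1}(Z)\to0 .
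\end{equation}
By (R1) and (R2), $\pi_*(Z)$ is finite dimensional and lies in odd degrees. Taking $t=2D$, we see that the universal covers of all leaves are elliptic, and that their even rational homotopy lies in degrees at most $2D$. By (R1) and (R3), all their higher connected covers are elliptic too.

From now on we fix
\[
t=2D\,(v(2D)+1),\qquad R=v(t)+1 .
\]
By \eqref{E:D} and Proposition \ref{P:low},
\begin{equation}\label{E:tR}
t\le C(m+1),\qquad R\le C .
\end{equation}
Let $2a_1-1,\dots,2a_r-1$ be the degrees of a homogeneous basis of $\pi_*(Z)$. By Lemma \ref{L:pi1}(2), the top cohomology of $\tilde L_0$ lies in degree $\ell-\rank\pi_1(L_0)$. So (R4) gives
\begin{equation}\label{E:dim}
\ell-Rt\le\sum_{i=1}^r(2a_i-1)\le\ell+t .
\end{equation}
Our task is to bound $r$ and the numbers $a_i$.

\begin{lem}\label{L:principal}
There are classes $y_i\in H^{2a_i}(B)$ such that, for all $U$, the homotopy fiber of $y:B_U\to\prod_iK(\QQ,2a_i)$ is $E_U$. Put $S=\QQ[y_1,\dots,y_r]$. If $n$ is even, then $H^*(B)$ is a free $S$-module of rank two. If $n$ is odd, then $H^{\mathrm{ev}}(B)=S/(e)$, where $e\in S$ has degree $n+1$, has no linear term, and may be zero.
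\end{lem}

\begin{proof}
The space $B$ is simply connected. By \eqref{E:ses}, its minimal model has generators $y_1,\dots,y_r$, which span the annihilator of $\pi_*(\sphere^n)$, and one or two further generators coming from $\sphere^n$. Exactly one generator $w$ has odd degree, so $dy_i$ is a multiple of $w$. We claim that $dy_i=0$.

If $n$ is even, then $\deg w=2n-1$, while $2a_i\le2n-2$ by (R4). The claim follows from minimality. If $n$ is odd and $dy_i\ne0$, then $2a_i+1\ge n+2a_j$ for some $j\ne i$. Then $(2a_i-1)+(2a_j-1)\ge n+4a_j-3>n+t$, which contradicts \eqref{E:dim}.

The classes $y_i$ vanish on $\sphere^n$. By \eqref{E:ses}, the resulting map $Z\to\prod K(\QQ,2a_i-1)$ is an equivalence. This proves the first statement. The rest follows from the Gysin sequence of the rational spherical fibration $B\to\prod K(\QQ,2a_i)$. The Euler class $e$ has no linear term because the first map in \eqref{E:ses} is injective.
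\end{proof}

We will use repeatedly that a space over $\prod K(\QQ,2a_i)$ has cohomology finitely generated over $S$ if its homotopy fiber has finite dimensional cohomology. This applies to $B_U$ whenever $U$ has the homotopy type of a compact manifold, and to its finite covers. It also applies to the universal cover and the higher connected covers of $P_tL$.

\subsection{Complex points of the cohomology rings}
For a space $Q$ over $B$, let $X(Q)$ be the set of ring homomorphisms $\chi:H^{\mathrm{ev}}(Q)\to\CC$. The group $\CC^*$ acts on $X(Q)$ by
\[
(\omega\chi)(c)=\omega^j\chi(c),\qquad c\in H^{2j}(Q).
\]
Evaluation on the classes $y_i$ gives an equivariant map $X(Q)\to\CC^r$.

For $q\in\CC^r$, let $\hat S_q$ be the completion of $S\otimes\CC$ at $q$. It is flat over $S$. If $H^*(Q)$ is finitely generated over $S$, then $H^{\mathrm{ev}}(Q)\otimes_S\hat S_q$ is a finite product of local rings, one for each point of $X(Q)$ over $q$. Its idempotents thus correspond to the sets of points over $q$.

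\begin{lem}\label{L:fiber}
Let $Q'\to Q\to K=K(\Pi,j)$ be a fibration such that $H^*(Q')$ is finitely generated over $S$. Assume that $\Pi$ has finite rank if $j\ge2$, and that it is finitely generated and virtually abelian if $j=1$. Then the image of $X(Q')\to X(Q)$ consists of the points that vanish on $H^{>0}(K)$. The nonempty fibers of this map are the orbits of $\pi_1(K)$.
\end{lem}

\begin{proof}
The Serre spectral sequence is multiplicative and $S$-linear. If $j$ is odd, it has finitely many columns. If $j$ is even, $E_2$ is a finitely generated module over the Noetherian ring $S\otimes H^*(K)$, so the increasing chain of submodules of boundaries stabilizes. In both cases the spectral sequence degenerates at a finite page.

Tensor it with $\hat S_q$. A $\pi_1(K)$-orbit of points over $q$ defines an idempotent in the zeroth column of $E_2\otimes\hat S_q$. Derivations annihilate idempotents, so this element survives and comes from $H^{\mathrm{ev}}(Q)\otimes\hat S_q$. Hence different orbits have different images.

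Let $I$ be the kernel of $H^{\mathrm{ev}}(Q)\to H^{\mathrm{ev}}(Q')$. Its elements have positive filtration, so they are nilpotent if $j$ is odd. If $j$ is even, the finite generation of $E_\infty$ shows that all elements of sufficiently high filtration lie in the ideal generated by $H^{>0}(K)$. In both cases, a point that vanishes on $H^{>0}(K)$ vanishes on $I$. It then extends to $H^{\mathrm{ev}}(Q')$, which is integral over $H^{\mathrm{ev}}(Q)/I$. The converse is clear.
\end{proof}

For a compact saturated set $A$, let $H(A)$ be the direct limit of the rings $H^{\mathrm{ev}}(B_U)$ over the saturated neighborhoods $U$ of $A$. Let $X_A$ be the set of ring homomorphisms $H(A)\to\CC$. In particular, $X_{\sphere^n}=X(B)$, and $X_L=X(P_tL)$ for a leaf $L$.

\begin{defn}
A \emph{marked leaf} is a pair $\xi=(L,\chi)$ with $\chi\in X_L$. Two marked leaves are \emph{isomorphic} if some diffeomorphism between the leaves carries one marking to the other. If $L'$ lies in a tube around $L$ and the projection $L'\to L$ carries $\chi'$ to $\chi$, we say that $(L',\chi')$ \emph{lies over} $(L,\chi)$.
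\end{defn}

\begin{lem}\label{L:glue}
Let $A$ be a compact saturated set.
\begin{enumerate}
\item If $X_A$ has a point over $q\in\CC^r$, then so does $X_L$ for some leaf $L\subset A$.
\item Let $\tau$ be a function on the marked leaves in $A$. Suppose that, for each $\xi$, we have $\tau(\xi')=\tau(\xi)$ for all sufficiently close $\xi'$ lying over $\xi$. Then $\tau(\xi)$ depends only on the image of $\xi$ in $X_A$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $q$ and put $\hat H(A)=H(A)\otimes_S\hat S_q$. By Lemma \ref{L:MV} and flatness, the map
\[
\hat H(A_1\cup A_2)\to\hat H(A_1)\times_{\hat H(A_1\cap A_2)}\hat H(A_2)
\]
is surjective, and its kernel has square zero. So it is bijective on idempotents. An idempotent that vanishes on a leaf vanishes on a neighborhood of that leaf. By compactness, an idempotent of $\hat H(A)$ is therefore determined by its values at the marked leaves over $q$. If there are no such marked leaves, then $1=0$ in $\hat H(A)$. This proves (1).

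For (2), fix a value $\tau_0$. For each leaf $L\subset A$, the finitely many markings over $q$ with $\tau=\tau_0$ define an idempotent on a small tube around $L$. By assumption, its value at a nearby marked leaf in $A$ is $1$ if $\tau=\tau_0$ there, and $0$ otherwise. Cover $A$ by finitely many compact saturated subsets of such tubes. By the first paragraph, the idempotents agree on the overlaps and glue to an idempotent of $\hat H(A)$. Its value at $\xi$ depends only on the image of $\xi$ in $X_A$.
\end{proof}

\subsection{Generic marked leaves}
Call a marked leaf $\xi$ \emph{generic} if all sufficiently close marked leaves lying over $\xi$ are isomorphic to $\xi$. The next result plays the role of the principal orbit theorem.

\begin{prop}\label{P:generic}
For each marked leaf $\xi=(L,\chi)$ there is an isomorphism class $\tau(\xi)$ with the following property. Every sufficiently small tube around $L$ contains generic marked leaves lying over $\xi$, and all of them belong to $\tau(\xi)$. Moreover, two generic marked leaves with the same image in $X(B)$ are isomorphic.
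\end{prop}

\begin{proof}
The stated property determines $\tau(\xi)$. Wherever $\tau$ is defined, it is therefore invariant under foliated diffeomorphisms and satisfies the hypothesis of Lemma \ref{L:glue}(2). In particular, the last assertion follows from the first. We prove the first by induction on $d=d(L)$. The case $d=0$ is trivial.

Let $T$ be a tube around $L$, and let $U\subset T$ be the complement of the stratum of $L$. Let $N\subset U$ be a sphere bundle in $P\times_G\nu'$. As a foliated manifold, $U$ is the product of $N$ with an open ball foliated by points. So $X_N=X(B_U)$ by Lemma \ref{L:MV}. Let $\iota$ be the foliated involution of $T$ given by multiplication by $-1$.

\emph{Claim: any two points in a fiber of $X_N\to X_L$ are equal or are exchanged by $\iota$.}

By \eqref{E:fib}, the maps $B_U\to B_T$ and $E_U\to E_T$ have the same homotopy fiber. It has the rational homology of $\sphere^{d-1}$, the homotopy fiber of $U\to T$. We pull this fibration back along the equivalence $P_tL\simeq B_T$, so that $\iota$ acts trivially on the base.

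If $d$ is odd, then $\iota$ acts by $-1$ on the reduced cohomology of the fiber. The Gysin sequence with twisted coefficients gives $H^*(B_T)=H^*(B_U)^\iota$. Hence $X_L=X_N/\iota$.

If $d$ is even, first pass to the cover of degree at most two on which the fibration is orientable. There the Thom class identifies the cohomology of $B_U$ with that of the homotopy fiber of the Euler class $B_T\to K(\QQ,d)$. By Lemma \ref{L:fiber}, the map on complex points is injective. It stays injective after dividing by the deck group. This proves the claim.

The marked leaves over $\xi$ in $T\setminus U$ are all isomorphic to $\xi$. If there is no marked leaf over $\xi$ in $U$, then $\xi$ is generic and we are done. Suppose that there is one. By induction, $\tau$ is defined on the marked leaves in $U$, and it is constant along the ball factor of $U$. By Lemma \ref{L:glue}, its restriction to $N$ factors through $X_N$. It is invariant under $\iota$. By the claim, it takes a single value $\tau_0$ on all marked leaves in $U$ that lie over $\xi$.

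By the product structure, generic marked leaves of class $\tau_0$ lie over, and arbitrarily close to, each marked leaf over $\xi$ in $T\setminus U$. If one of the latter is generic, it therefore belongs to $\tau_0$ as well. So $\tau(\xi)=\tau_0$ has the required property.
\end{proof}

\subsection{Roots of unity}
We come to the crystallographic restriction. Put $N_0=2R^2t$.

\begin{prop}\label{P:roots}
We have $r\le R+1$. If $q\ne0$ lies in the image of $X(B)\to\CC^r$, then $\gcd\{a_i: q_i\ne0\}\le N_0$.
\end{prop}

\begin{proof}
For a leaf $L$ and $2\le j\le t+1$, let $Q_j$ be the $(j-1)$-connected cover of $P_tL$. Then $Q_{t+1}$ is contractible, and $H^j(Q_j)=\operatorname{Hom}(\pi_j(L),\QQ)$ for $j\le t$. By Lemma \ref{L:fiber},
\begin{equation}\label{E:tower}
X_L=X(Q_2)/\pi_1(L),\qquad X(Q_{j+1})=\{\chi\in X(Q_j):\chi(H^j(Q_j))=0\}.
\end{equation}
Here the last condition is void for odd $j$. Thus at most $R$ homogeneous equations cut the affine cone $X(Q_2)$ down to a point, and so $\dim X_L\le R$. By Lemma \ref{L:principal}, the image of $X(B)$ in $\CC^r$ has dimension at least $r-1$. By Lemma \ref{L:glue}(1), it is covered by the images of the sets $X_L$. Finitely many of them suffice, since finitely many tubes cover $\sphere^n$. Hence $r\le R+1$.

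Let $N$ be the greatest common divisor in question, and let $\omega$ be a primitive $N$-th root of unity. Then $\omega$ fixes $q$. At most two points of $X(B)$ lie over $q$, so $\omega^2$ fixes each of them. By Lemma \ref{L:glue}(1) and Proposition \ref{P:generic}, there is a generic marked leaf $(L,\chi)$ over $q$. The marked leaf $(L,\omega^2\chi)$ is generic too, and has the same image in $X(B)$. So some diffeomorphism $h$ of $L$ carries $\chi$ to $\omega^2\chi$.

Lift $\chi$ to $\chi_2\in X(Q_2)$. By \eqref{E:tower}, a suitable lift $\tilde h$ of $h$ to $\tilde L$ carries $\chi_2$ to $\omega^2\chi_2$. Now lift $\chi_2$ to points $\chi_j\in X(Q_j)$ for as long as possible. These lifts are unique, so $\tilde h$ carries $\chi_j$ to $\omega^2\chi_j$. Since $q\ne0$, there is no lift to the contractible space $Q_{t+1}$. So for some even $j\le t$, the point $\chi_j$ is nonzero on $H^j(Q_j)$.

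Its restriction to $H^j(Q_j)$ is an eigenvector of $\tilde h$ in $\pi_j(L)\otimes\CC$, with eigenvalue $\omega^j$. Thus $\omega^j$ is an eigenvalue of a rational matrix of size at most $R$. Its order $N'$ satisfies $\sqrt{N'/2}\le\varphi(N')\le R$, where $\varphi$ is Euler's function. Therefore $N\le jN'\le2R^2t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:top} and of Theorem \ref{T:main}(2)]
If $n$ is even, then $X(B)\to\CC^r$ is onto. Proposition \ref{P:roots}, applied to the coordinate axes, gives $a_i\le N_0$ for all $i$.

If $n$ is odd, the image of $X(B)$ is $\{e=0\}$. Suppose that $a_i>N_0$. Then $e$ does not vanish on the $i$-th axis, so it contains a monomial $y_i^b$ with $b\ge2$. Hence $a_i$ divides $(n+1)/2$, and $a_i\le(n+1)/4$. Suppose that also $a_j>N_0$ for some $j\ne i$. The weighted homogeneous polynomial $e$ has a nontrivial zero in the $(i,j)$-plane, so $\gcd(a_i,a_j)\le N_0$. Therefore
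\[
a_ia_j=\gcd(a_i,a_j)\operatorname{lcm}(a_i,a_j)\le N_0n .
\]

In both cases, all $a_i$ but at most one are at most $N_0+\sqrt{N_0n}$, and the possible exception is at most $(n+1)/4$. By \eqref{E:dim},
\[
n-k\le Rt+\frac{n+1}2+2(R+1)\big(N_0+\sqrt{N_0n}\big).
\]
Together with \eqref{E:tR}, this yields $n\le C(m+1)$.

By (R4), the rational homotopy and cohomology of $\tilde L$ lie in degrees below $2n$. So Proposition \ref{P:low} bounds all of it, which completes the induction. Theorem \ref{T:main}(2) follows from \eqref{E:local}.
\end{proof}

\section{Basic polynomials and principal curvatures}\label{S:poly}

We extend $\fol$ to its cone on $V=\RR^{n+1}$, and we write $H_x\subset V$ for the normal space of the leaf through $x$. This is a linear subspace containing $x$. It meets every leaf, because a shortest segment from $x$ to a leaf is horizontal. Let $V_1$ be the open set of regular points and face points. Its complement has codimension at least two. The mean curvature of the regular leaves is basic \cite{AR}, so the Laplacian preserves basic functions.

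\subsection{The volume polynomial}

\begin{lem}\label{L:hartogs}
Let $f$ be a smooth basic function on $V_1$, positively homogeneous of integer degree $d$. Suppose that $f$ agrees with a polynomial on $H_x\cap V_1$ for every principal point $x$. Then $f$ is the restriction of a polynomial on $V$.
\end{lem}

\begin{proof}
If $d<0$, then $f=0$. We use induction on $d$, and first show that $\Delta f$ satisfies the hypotheses with degree $d-2$.

Let $L$ be a principal leaf, with shape operators $A_v$. Consider the map $\Phi(x,v)=x+v$ on the normal bundle of $L$. The function $f\circ\Phi$ and the pulled back metric are polynomial in $v$, with coefficients that are smooth in $x$. The Jacobian of $\Phi$ is $\det(1-A_v)$. By the coordinate formula for the Laplacian, $\Delta f(x+v)$ is a polynomial in $v$ divided by a power of $\det(1-A_v)$.

Since $A_v$ is symmetric, the rational function $s\mapsto\Delta f(x+sv)$ can only have real poles. For almost all $(x,v)$, with $x$ ranging over the principal points, the line $x+\RR v$ lies in $V_1$. Then there are no real poles either, and the function is a polynomial in $s$. If also $v\in V_1$, its degree is at most $d-2$ by homogeneity. By continuity, the derivatives of order greater than $d-2$ at $s=0$ vanish for all $(x,v)$. So $\Delta f$ is a polynomial on each $H_x$. By induction, it is a polynomial on $V$.

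Since $f$ is basic and a single space $H_x$ meets all leaves, $f$ is bounded on bounded sets. Its gradient is horizontal, and along horizontal lines $f$ is a polynomial of degree at most $d$. So $\nabla f$ is bounded on bounded sets as well, and $f$ extends to a locally Lipschitz function on $V$. For locally Lipschitz functions, closed sets of codimension two are removable for the Poisson equation \cite[Proposition 3.4]{LR}. So $f$ is of class $C^2$ on $V$, with polynomial Laplacian. It is then smooth and homogeneous, hence a polynomial.
\end{proof}

\begin{prop}\label{P:volume}
The squared volume of the principal leaves extends to a polynomial $\mathcal V$ of degree $2\ell$ on $V$. If $k,m\ge1$, then some homogeneous basic polynomial of degree at most $4\ell/m$ is non-constant on $\sphere^n$.
\end{prop}

\begin{proof}
Let $L$ be a principal leaf, $x\in L$ and $v\in H_x$. Extend $v$ to a basic normal field along $L$. If $x+v$ is principal, then $y\mapsto y+v(y)$ is a diffeomorphism from $L$ onto the leaf through $x+v$, by equifocality \cite{AT}. The square $J(y,v)$ of its Jacobian is a polynomial in $v$. It is independent of $y$ for small $v$, because the mean curvature is basic, and hence for all $v$. So $\mathcal V(x+v)=\mathcal V(x)J(x,v)$ is a polynomial on $H_x$.

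The function $\mathcal V$ extends smoothly over the regular points. Near a face point of multiplicity $\mu$, let $\varrho$ be the distance to the singular set. Pass to the finite cover of a tube on which the leaves fiber over the central leaf with connected fibers. The regular leaves are then the normal sphere bundles of radius $\varrho$ of the singular set, restricted to its leaves. Integrating in polar coordinates gives
\begin{equation}\label{E:face}
\mathcal V=(\varrho^2)^\mu\cdot u,\qquad u\text{ smooth and positive.}
\end{equation}
So $\mathcal V$ is smooth on $V_1$, and it is a polynomial by Lemma \ref{L:hartogs}.

Write $\mathcal V=\prod_j\Theta_j^{\,j}$, where the $\Theta_j$ are homogeneous, square-free and pairwise coprime. The product of the $\Theta_j$ remains square-free in the ring of real formal power series at any point. At a face point, $\varrho^2$ is irreducible in this ring. Hence \eqref{E:face} shows that $\Theta_m$ vanishes on $\Sigma_m$. Clearly $\deg\Theta_m\le2\ell/m$. By \cite[Section 4]{LR}, the leafwise average of $\Theta_m^2$ is a homogeneous basic polynomial of the same degree as $\Theta_m^2$. It is nonzero. It vanishes on $\Sigma_m$, because $\Theta_m^2$ is uniformly small on the leaves close to $\Sigma_m$.
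\end{proof}

\subsection{A normal direction with few principal curvatures}
The inner product of the gradients of two basic polynomials is again basic. This operation, studied in \cite{MR2}, turns one polynomial of low degree into a coarser local foliation of low degree.

\begin{lem}\label{L:special}
Suppose that a homogeneous basic polynomial $f$ of degree $d$ is non-constant on $\sphere^n$. Then every point $x$ in an open dense subset of $\sphere^n$ has a unit normal vector $\zeta\in T_x\sphere^n$ such that the number of distinct eigenvalues of $A_\zeta$ is bounded in terms of $d$ and $k$.
\end{lem}

\begin{proof}
Start with $f_0=|x|^2$ and $f_1=f$. Whenever some $\langle\nabla f_i,\nabla f_j\rangle$ is algebraically independent of the current list, add it to the list. At most $k+1$ basic polynomials are algebraically independent. So we end with a map $\Psi=(f_0,\dots,f_p)$, where $1\le p\le k$ and $\deg f_i\le2^kd$.

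Let $x\in\sphere^n$ be a principal point at which $d\Psi$ has rank $p+1$. Near $x$, the functions $\langle\nabla f_i,\nabla f_j\rangle$ are constant on the fibers of $\Psi$. So $\Psi$ is a Riemannian submersion near $x$, for a suitable metric on the target. Let $L'$ be the local fiber through $x$, and let $H'$ be its normal space at $x$. Choose constants $c_i$ such that the normal field $\zeta=\sum c_i\nabla f_i$ along $L'$ has length one at $x$ and is orthogonal to $x$ there.

For $y\in L'$, put $z_s(y)=y+s\zeta(y)$. The following statements hold for small $s$. They are polynomial identities in $s$, so they hold for all $s$:
\begin{enumerate}
\item[(i)] $\Psi(z_s(y))$ and $d\Psi_{z_s(y)}(\zeta(y))$ do not depend on $y$;
\item[(ii)] $\zeta(y)\wedge\nabla f_0\wedge\dots\wedge\nabla f_p=0$ at $z_s(y)$.
\end{enumerate}
Let $J(s)$ be the determinant of $d\Psi_{z_s(x)}|_{H'}$. This is a nonzero polynomial of degree less than $E=(k+1)2^kd$.

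Let $w\in T_xL'$ be a principal direction of $L'$ for $\zeta$, with principal curvature $1/s$. We claim that $J(s)=0$. Suppose not. The derivative $\partial_wz_s$ lies in $H'$, and by (i) it lies in the kernel of $d\Psi$. So $\partial_wz_s=0$. Moreover, $d\Psi$ has full rank at $z_s(x)$. By (i) and (ii), $\zeta(y)$ is then the value at $z_s(y)$ of a fixed smooth vector field, namely the horizontal lift of a constant vector. Hence $\partial_w\zeta=0$ and $w=\partial_wz_s-s\,\partial_w\zeta=0$, a contradiction.

So $L'$ has at most $E$ distinct principal curvatures in the direction $\zeta$. The leaf $L$ through $x$ is locally contained in $L'$, with codimension at most $k$. Its shape operator is the compression of that of $L'$ to $T_xL$. Each eigenspace of $L'$ meets $T_xL$ in a subspace of codimension at most $k$. Therefore $A_\zeta$ has at most $(k+1)E$ distinct eigenvalues.
\end{proof}

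\subsection{From one direction to all directions}
It remains to control how the principal curvatures split when the direction is perturbed. This is governed by the slices.

\begin{proof}[Proof of Theorem \ref{T:main}(1)]
We first treat regular leaves, by induction on $k$. The case $k=1$ is M\"unzner's theorem \cite{Mun}. Let $k\ge2$, and let $g'$ be the bound in codimension $k-1$. If $m=0$, then $n$ is bounded by Theorem \ref{T:top} and there is nothing to prove. If $m\ge1$, then $\ell/m$ is bounded by Theorem \ref{T:top}. So Proposition \ref{P:volume} and Lemma \ref{L:special} provide a unit normal vector $\zeta$ at a principal point $x$ with a bounded number of principal curvatures.

Let $\rho=(\rho_i)$ generate the basic polynomials \cite{LR}. We may assume that $d\rho$ has its maximal rank $k+1$ at $x$. On the set of points with this property, the characteristic polynomial of the shape operator in the direction $\sum c_i\nabla\rho_i$ depends rationally on the point and on the $c_i$. The number of distinct principal curvatures is lower semicontinuous on the manifold of unit normal vectors to regular leaves. It follows that this number attains its maximum on an open dense subset.

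In a small connected neighborhood $\mathcal U$ of $\zeta$, the characteristic polynomial splits into factors with analytic coefficients, one for each eigenvalue of $A_\zeta$. On an open dense subset $\mathcal U'\subset\mathcal U$, each factor has a constant number of distinct roots. It therefore suffices to bound this number for each factor separately, at one vector of $\mathcal U'$ that may depend on the factor.

Let $\gamma$ be the geodesic with $\gamma'(0)=\zeta$, and consider the factor belonging to the focal time $t_0$. Put $y=\gamma(t_0)$ and $\delta=\ell-\dim L_y$. By \eqref{E:focal}, the factor has degree at most $\delta+k-1$. So we may assume $\delta>0$.

The slice foliation at $y$ has dimension $\delta$, and $\gamma'(t_0)$ is a regular point of it. Choose a horizontal line $c(s)=w+s\eta$ in the slice with the following properties: $w$ is regular, $\eta$ is a regular unit vector close to $\gamma'(t_0)$, and $c$ misses the origin and meets only regular points and face points. The line projects to a horizontal half circle from $-\eta$ to $\eta$ in the unit sphere of the slice. By \eqref{E:cross}, it contains at most $g'$ face points $c(s_j)$, and their multiplicities satisfy
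\[
\sum_j\mu_j\ge\delta-kg' .
\]

When we rescale the metric at $y$ by $1/\epsilon$, the foliation converges smoothly to the product of $T_yL_y$ with the slice foliation \cite[Section 2.1]{LT}. So there are horizontal geodesics $\gamma_\epsilon$ such that the curves $s\mapsto\gamma_\epsilon(t_0+\epsilon s)$ converge to $c$ after rescaling. If $\eta$ is close enough to $\gamma'(t_0)$, then $\gamma_\epsilon'(0)\in\mathcal U$ for small $\epsilon$. After a further small perturbation, $\gamma_\epsilon'(0)\in\mathcal U'$.

The functions $s\mapsto\epsilon^{-1}\sin d_{\Sigma_{\mu_j}}(\gamma_\epsilon(t_0+\epsilon s))$ converge to a nonnegative function with an isolated zero at $s_j$. Such a function is not concave on any interval around $s_j$. By \eqref{E:concave}, for small $\epsilon$ the geodesic $\gamma_\epsilon$ must meet $\Sigma_{\mu_j}$ at a parameter $s$ close to $s_j$. By \eqref{E:focal}, this is a focal point of multiplicity at least $\mu_j$.

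Thus at most $g'$ roots of our factor account for a total multiplicity of at least $\delta-kg'$. The factor therefore has at most $g'+kg'+k$ distinct roots. This gives a bound $g$ for all regular leaves.

Finally, let $L$ be a singular leaf. By semicontinuity, it suffices to consider normal geodesics $\gamma$ that meet the regular part. The function $\delta(t)$ has period $\pi$, so we can apply \eqref{E:cross} at any regular point of $\gamma$. It shows that there are at most $g$ singular times in $(0,\pi)$, and that the values of $\delta$ at these times add up to at least $\ell-kg-\delta(0)=\dim L-kg$. By \eqref{E:focal}, $L$ has at most $(k+1)g$ distinct principal curvatures in the direction $\gamma'(0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:gap}]
If $m\ge1$, the polynomial is provided by Proposition \ref{P:volume} and Theorem \ref{T:top}. If $m=0$, then $n$ is bounded. If in addition there is a singular leaf, then $\mathcal V$ vanishes on it and is the required polynomial. Otherwise $\fol$ is regular. By \cite{LW}, it is then the foliation by points, the Hopf fibration of $\sphere^{15}$, or the orbit foliation of a representation of $\mathrm{SU}(2)$ or of the circle. In bounded dimension, only the circle yields infinitely many foliations up to congruence. Its non-transitive representations are reducible, so they have quadratic invariants that are non-constant on the sphere.

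A polynomial of degree $d$ restricts to a trigonometric polynomial of degree at most $d$ on each great circle. If it is non-constant on $\sphere^n$, then Bernstein's inequality shows that its maximum and minimum sets are at distance at least $2/d$. This gives the diameter bound.

Suppose that $k\ge2$ and that all sectional curvatures of the principal part of $Y$ are at least $\kappa$. A generic horizontal geodesic projects to a geodesic in the orbifold part of $Y$ \cite{LT}. By Riccati comparison, every interval of length $\pi/\sqrt\kappa$ contains a point conjugate to the initial point. These are focal points of the initial leaf. So Theorem \ref{T:main}(1) bounds $\kappa$.
\end{proof}

\begin{thebibliography}{GLLM}

\bibitem[AR]{AR} M. Alexandrino and M. Radeschi, \emph{Isometries between leaf spaces}, Geom. Dedicata \textbf{174} (2015).

\bibitem[AT]{AT} M. Alexandrino and D. T\"oben, \emph{Equifocality of a singular Riemannian foliation}, Proc. Amer. Math. Soc. \textbf{136} (2008).

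\bibitem[BK]{BK} A. Bousfield and D. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[Che]{Che} J. Cheeger, \emph{Critical points of distance functions and applications to geometry}, in: Lecture Notes in Math. 1504, Springer, 1991.

\bibitem[DI]{DI} D. Dugger and D. Isaksen, \emph{Topological hypercovers and $\mathbb A^1$-realizations}, Math. Z. \textbf{246} (2004).

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Math. 205, Springer, 2001.

\bibitem[Fuj]{Fuj} T. Fujioka, \emph{Uniform boundedness on extremal subsets in Alexandrov spaces}, arXiv:1809.00603.

\bibitem[GR]{GR} F. Galaz-Garc\'ia and M. Radeschi, \emph{Singular Riemannian foliations and applications to positive and non-negative curvature}, J. Topol. \textbf{8} (2015).

\bibitem[GLLM]{GLLM} C. Gorodski, C. Lange, A. Lytchak and R. Mendes, \emph{A diameter gap for quotients of the unit sphere}, J. Eur. Math. Soc. \textbf{25} (2023); arXiv:1903.12619.

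\bibitem[GL]{GL} C. Gorodski and A. Lytchak, \emph{The curvature of orbit spaces}, Geom. Dedicata \textbf{190} (2017).

\bibitem[Gro]{Gro} M. Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981).

\bibitem[GH]{GH} K. Grove and S. Halperin, \emph{Dupin hypersurfaces, group actions and the double mapping cylinder}, J. Differential Geom. \textbf{26} (1987).

\bibitem[GMP]{GMP} K. Grove, A. Moreno and P. Petersen, \emph{The boundary conjecture for leaf spaces}, arXiv:1804.01656.

\bibitem[HPT]{HPT} W.-Y. Hsiang, R. Palais and C.-L. Terng, \emph{The topology of isoparametric submanifolds}, J. Differential Geom. \textbf{27} (1988).

\bibitem[KR]{KR} E. Khalili Samani and M. Radeschi, \emph{On the topology of leaves of singular Riemannian foliations}, arXiv:2203.15910.

\bibitem[LR]{LR} A. Lytchak and M. Radeschi, \emph{Algebraic nature of singular Riemannian foliations in spheres}, J. Reine Angew. Math. \textbf{744} (2018); arXiv:1504.04039.

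\bibitem[LT]{LT} A. Lytchak and G. Thorbergsson, \emph{Curvature explosion in quotients and applications}, J. Differential Geom. \textbf{85} (2010); arXiv:0709.2607.

\bibitem[LW]{LW} A. Lytchak and B. Wilking, \emph{Riemannian foliations of spheres}, Geom. Topol. \textbf{20} (2016).

\bibitem[MR1]{MR} R. Mendes and M. Radeschi, \emph{A slice theorem for singular Riemannian foliations, with applications}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem[MR2]{MR2} R. Mendes and M. Radeschi, \emph{Singular Riemannian foliations and their quadratic basic polynomials}, Transform. Groups \textbf{25} (2020).

\bibitem[Mun]{Mun} H. F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. \textbf{251} (1980) and \textbf{256} (1981).

\bibitem[Per]{Per} G. Perelman, \emph{Alexandrov's spaces with curvatures bounded from below II}, preprint, 1991.

\bibitem[Pup]{Pup} V. Puppe, \emph{A remark on ``homotopy fibrations''}, Manuscripta Math. \textbf{12} (1974).

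\bibitem[Qui]{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. \textbf{94} (1971).

\bibitem[Rad]{Rad} M. Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem[Spi]{Spi} W. Spindeler, \emph{Nonnegatively curved quotient spaces with boundary}, arXiv:1510.01908.

\bibitem[Wil]{Wil} B. Wilking, \emph{Positively curved manifolds with symmetry}, Ann. of Math. \textbf{163} (2006).

\end{thebibliography}

\end{document}
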